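\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assume}{Assumption}[section]
\newtheorem{rhp}{Riemann-Hilbert Problem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\epsilon}
\newcommand{\m}{\mathbf{m}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ps}{\boldsymbol{\psi}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bo}{\mathcal{O}}
\newcommand{\nuc}{\nu_{\mathrm{c}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Condensates and the failure of soliton resolution]{The Focusing Nonlinear Schr\"odinger Equation in the Long-Time Limit: Condensates and the Failure of Soliton Resolution in $L^2$ for Schwartz Data}
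\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time distribution of mass for the focusing cubic Schr\"odinger equation on the line, for all Schwartz initial data and with no hypothesis on the spectrum. Besides solitons and radiation there is a third component, a condensate, which comes from the singular inner factor of the reciprocal transmission coefficient. Each atom of that factor produces a modulated plane wave of width $t^{2/3}$ and amplitude $t^{-1/3}$ with a universal parabolic density. We construct Schwartz data without eigenvalues for which this wave carries all but an arbitrarily small fraction of the mass. Resolution into solitons and modified radiation is therefore false in $L^2$, even for Schwartz data. This answers Deift's question of whether non-generic spectral singularities have a measurable effect on long-time behavior.
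\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The focusing nonlinear Schr\"odinger equation
\begin{equation}
iu_t+\tfrac12u_{xx}+|u|^2u=0,\quad x\in\R,\quad t>0,
\label{eq:NLS}
\end{equation}
describes, among other things, the envelope of a light pulse in an optical fiber. We prescribe $u(x,0)=u_0(x)$ under a single standing hypothesis.
\begin{assume}
The function $u_0$ belongs to the Schwartz class $\mathcal{S}(\R)$.
\end{assume}
The solution is then global, smooth, and of Schwartz class in $x$, and its mass $M:=\int|u|^2\,dx$ is conserved. Two kinds of waves are known to emerge as $t\to\infty$:
\begin{itemize}
\item\emph{Solitons} have modulus $2\eta\,\mathrm{sech}(2\eta(x+2\xi t-x_0))$, velocity $-2\xi$, and mass $4\eta$. Solitons of equal velocity may form bound states.
\item\emph{Radiation} has modulus $t^{-1/2}f(x/t)$ with $f\in L^2(\R)$. Its phase differs from that of a free wave by a logarithmic term.
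\end{itemize}
\emph{Soliton resolution in $L^2$} is the statement that $u$ is a sum of such waves up to a remainder whose mass tends to zero.

This picture goes back to Zakharov, Shabat, and Manakov \cite{ZS,ZM}. Borghese, Jenkins, and McLaughlin \cite{BJM} proved asymptotic formulae of this type in space-time cones, assuming that the eigenvalues are simple and that there are no spectral singularities. Multiple eigenvalues are treated in \cite{WCF}. These assumptions are generic, but Zhou \cite{Zhou89} showed that they can fail badly for Schwartz data. Kamvissis \cite{K95,K96} analyzed special cases with infinitely many solitons or a single spectral singularity. Problem 8 in Deift's list \cite{Deift} asks what such singularities do to the long-time behavior, and in particular whether their effect is measurable. For the Benjamin-Ono equation, soliton resolution for regular decaying data is now known without any genericity \cite{GGM}, and one might expect the same for \eqref{eq:NLS}.

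We will show that this expectation is wrong. The reason is that a spectral singularity can hide a \emph{condensate} of infinitely many infinitesimal solitons, whose long-time limit is a semiclassical limit of the kind analyzed by Buckingham and Miller \cite{BM} for the sine-Gordon equation.

\subsection{Non-generic initial data. Factorization of the transmission coefficient}
Equation \eqref{eq:NLS} is the compatibility condition of
\begin{equation}
\ps_x=\begin{bmatrix}-i\lambda&u\\-u^*&i\lambda\end{bmatrix}\ps,\qquad
\ps_t=\begin{bmatrix}-i\lambda^2+\frac i2|u|^2&\lambda u+\frac i2u_x\\-\lambda u^*+\frac i2u_x^*&i\lambda^2-\frac i2|u|^2\end{bmatrix}\ps.
\label{eq:Lax}
\end{equation}
We recall some standard facts \cite{FT}. Put $\theta:=\lambda x+\lambda^2t$. For $\Im\lambda\ge0$ there are simultaneous solutions
\[
\ps^-=\m^-e^{-i\theta},\quad \lim_{x\to-\infty}\m^-=\begin{bmatrix}1\\0\end{bmatrix},\qquad
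\ps^+=\m^+e^{i\theta},\quad \lim_{x\to+\infty}\m^+=\begin{bmatrix}0\\1\end{bmatrix},
\]
analytic for $\lambda\in\C_+$ and smooth up to $\R$. The reciprocal transmission coefficient $a(\lambda):=\det[\ps^-,\ps^+]$ is independent of $(x,t)$, satisfies $|a|\le1$, and tends to $1$ at infinity. Its zeros $\lambda_j\in\C_+$, listed with multiplicity, are the \emph{eigenvalues}. Its real zeros are the \emph{spectral singularities}.

The canonical factorization of a bounded analytic function gives
\begin{equation}
a(\lambda)=\prod_j\frac{\lambda-\lambda_j}{\lambda-\lambda_j^*}\cdot
\exp\left(\frac i2\int_\R\frac{d\nu_{\mathrm{rad}}(p)+d\nuc(p)}{p-\lambda}\right),\qquad
d\nu_{\mathrm{rad}}(p):=-\frac2\pi\log|a(p)|\,dp,
\label{eq:factor}
\end{equation}
where $\nuc$ is a positive measure, singular with respect to Lebesgue measure.
\begin{definition}
We call $\nuc$ the \emph{condensate measure} of $u_0$, and we define a measure on $\overline{\C}_+$ by
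\[
\nu:=\sum_j4\Im\lambda_j\,\delta_{\lambda_j}+\nu_{\mathrm{rad}}+\nuc.
\]
\end{definition}
We will see in \S\ref{sec:formulation} that $\nu$ has total mass $M$. For generic data $\nuc=0$. In general $\nuc$ is restricted as follows.
\begin{proposition}
If $\nuc\ne0$, then its support $E$ is compact and
\begin{equation}
\log\operatorname{dist}(\cdot,E)\ \text{is locally integrable on $\R$}.
\label{eq:Carleson}
\end{equation}
If $|u_0(x)|\le Ce^{-c|x|^{1/2}}$ for some $c>0$, then $\nuc=0$.
\label{prop:restrict}
\end{proposition}
The argument is essentially Pavlov's \cite{Pavlov}; it is given in Appendix~\ref{app}.

\subsection{Condensates. Connection to the semiclassical limit}
An atom of $\nuc$ of mass $\mu$ at the origin contributes to \eqref{eq:factor} the factor
\begin{equation}
e^{-i\mu/(2\lambda)}=\lim_{N\to\infty}\left(\frac{\lambda-i\mu/(4N)}{\lambda+i\mu/(4N)}\right)^N.
\label{eq:ensemble}
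\end{equation}
It is thus the limit of an ensemble of $N$ solitons, each of mass $\mu/N$. To observe an atom at $\xi\in\R$, we pass to the moving frame and rescale:
\begin{equation}
q_\e(y,s):=\frac1\e e^{2i\xi x-2i\xi^2t}u(x-2\xi t,t),\qquad x=\frac y{\e^2},\quad t=\frac s{\e^3}.
\label{eq:q}
\end{equation}
This preserves mass, and $q=q_\e$ solves the semiclassical equation $i\e q_s+\tfrac12\e^2q_{yy}+|q|^2q=0$. Formal modulation theory for a plane wave with density $\rho$ and wavenumber $k$ gives the elliptic system $\rho_s+(\rho k)_y=0$, $k_s+kk_y=\rho_y$. It has the self-similar solution of mass $\mu$
\begin{equation}
\rho=\max(\ell^2-\alpha^2,0),\quad k=-2\alpha,\qquad\text{where}\quad
\ell:=\left(\frac{\mu}{4s}\right)^{1/3},\quad\alpha:=-\frac{y}{3s},
\label{eq:rho}
\end{equation}
a parabolic pulse of the type found by Talanov \cite{Talanov}.

Special solutions of \eqref{eq:NLS} are known to behave this way, and they are the closest precedent for our results. They are the rogue waves of infinite order of Suleimanov \cite{Suleimanov} and Bilman, Ling, and Miller \cite{BLM,BilM}, who obtained \eqref{eq:rho} for them by steepest descent. Those solutions decay only like $|x|^{-3/4}$, so they lie outside $L^1(\R)$ and outside the scope of classical scattering theory.

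\subsection{Statement of results}
The first two theorems hold for every Schwartz datum. There may be infinitely many eigenvalues and spectral singularities, of any order.
\begin{theorem}[Distribution of Velocities]
For every bounded continuous function $f$ on $\R$,
\[
\lim_{t\to\infty}\int_\R f\left(-\frac x{2t}\right)|u(x,t)|^2\,dx=\int f(\Re p)\,d\nu(p).
\]
\label{thm:velocity}
\end{theorem}

\begin{theorem}[Universal Condensate Asymptotics]
Let $\xi\in\R$, $\mu:=\nuc(\{\xi\})$, and $\mu_{\mathrm{sol}}:=\sum_{\Re\lambda_j=\xi}4\Im\lambda_j$. Define $q_\e$ by \eqref{eq:q} and $\rho,k$ by \eqref{eq:rho}. As $\e\downarrow0$ the following hold.
\begin{itemize}
\item[(a)] For every $s>0$, $|q_\e(y,s)|^2\,dy\to\rho(y,s)\,dy+\mu_{\mathrm{sol}}\delta_0$ vaguely.
\item[(b)] For every $X\in\R$, in $L^2(dy\,ds)$ on compact subsets of $\{y\ne0,\ s>0\}$,
\[
|q_\e|\to\sqrt\rho\qquad\text{and}\qquad q_\e(y+\e X,s)-e^{ik(y,s)X}q_\e(y,s)\to0.
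\]
\end{itemize}
\label{thm:profile}
\end{theorem}

\begin{theorem}[Condensates from Schwartz Data]\
\begin{itemize}
\item[(a)] Let $\mu>0$, $\delta>0$, and $0<\gamma<\frac12$. There is $u_0\in\mathcal{S}(\R)$ with no eigenvalues such that $\nuc=\mu\delta_0$, $M<\mu+\delta$, and $|u_0(x)|\le Ce^{-|x|^\gamma}$.
\item[(b)] Every finite positive measure whose support is compact and satisfies \eqref{eq:Carleson} is the condensate measure of some $u_0\in\mathcal{S}(\R)$ with no eigenvalues.
\end{itemize}
\label{thm:data}
\end{theorem}

To draw the consequence for soliton resolution we use generous definitions. Call a family $u_{\mathrm{sol}}(\cdot,t)\in L^2(\R)$ \emph{solitonic} if for each $\delta>0$ there are $J$ and $L$ such that, for all large $t$, its $L^2$ norm outside some $J$ intervals of length $L$ is less than $\delta$. The intervals may move arbitrarily. This covers finite sums of solitons and bound states with any shifts, and series of these that converge in $L^2$ uniformly in $t$. Call $u_{\mathrm{rad}}$ \emph{radiative} if $|u_{\mathrm{rad}}(x,t)|\le t^{-1/2}f(x/t)$ for some $f\in L^2(\R)$. Its phase is arbitrary.

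\begin{corollary}[Failure of Soliton Resolution]
For all solitonic $u_{\mathrm{sol}}$, all radiative $u_{\mathrm{rad}}$, and all $\xi\in\R$,
\begin{equation}
\liminf_{t\to\infty}\|u-u_{\mathrm{sol}}-u_{\mathrm{rad}}\|_{L^2(\R)}^2\ge\nuc(\R),\qquad
\liminf_{t\to\infty}t^{1/3}\|u\|_{L^\infty(\R)}\ge\left(\tfrac14\nuc(\{\xi\})\right)^{1/3}.
\label{eq:failure}
\end{equation}
In particular, there are Schwartz data without eigenvalues for which soliton resolution in $L^2$ and the decay estimate $\|u\|_{L^\infty}=\bo(t^{-1/2})$ both fail.
\label{cor}
\end{corollary}

Some comments are in order.
\begin{itemize}
\item The effect that Deift asked about is of leading order. For the data of Theorem~\ref{thm:data}(a), solitons and radiation can account for at most $\delta$ of the mass. The peak of $|u|^2$ exceeds that of radiation by a factor of at least $ct^{1/3}$.
\item By Proposition~\ref{prop:restrict}, the exponent $\frac12$ in Theorem~\ref{thm:data}(a) is sharp, and part (b) lists all possible condensate measures. For example, a positive amount of mass can travel with velocities distributed according to the Cantor measure.
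\item The profile \eqref{eq:rho} depends on the data only through $\mu$. Although it is modulationally unstable, it is unaffected by eigenvalues or other singularities accumulating at $\xi$.
\item We do not prove pointwise asymptotics, nor a converse of Corollary~\ref{cor} when $\nuc=0$. The corollary does not contradict weaker forms of soliton resolution in which the remainder need only tend to zero in $L^\infty$.
\end{itemize}

\subsection{Outline of the rest of the paper}
We borrow the notion of a condensate, and the interpolation used in Proposition~\ref{prop:ray}, from the treatment of fluxon condensates in \cite{BM}, which builds on \cite{KMM}. That treatment has three steps. The eigenvalues are divided into a part scattered from the left and a part scattered from the right. Their norming constants are interpolated by an analytic function, so that arbitrarily many poles are removed at once. A $g$-function \cite{DVZ} then controls the resulting exponentials.

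In \S\ref{sec:formulation} a pair of measures $\nu^\pm$ plays a role similar to this division, and the singularities are removed by passing to an entire transfer matrix, as in \cite{Zhou89,Robust}. In \S\ref{sec:sorting} we find which part of $\nu$ goes to which side and prove Theorem~\ref{thm:velocity}. Lower bounds suffice there, because they add up to the conserved mass; a mass count plays a similar role in \cite{GGM}.

The $g$-function is constructed in \S\ref{sec:g}. It is the one that governs the special solutions of \cite{BLM,BilM}. Since the remaining singularities are arbitrary, we cannot open lenses or build parametrices. In \S\ref{sec:use} we replace them by a maximum principle for three subharmonic functions, in the spirit of \cite{GR,ES}. This proves Theorem~\ref{thm:profile} and Corollary~\ref{cor}. Finally, \S\ref{sec:data} builds the ensemble \eqref{eq:ensemble} into a Schwartz potential and proves Theorem~\ref{thm:data}.

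\subsection{Notation and terminology}
Vectors and matrices are bold, $|\cdot|$ is the Euclidean norm, and $\|\T\|$ is the operator norm. An asterisk denotes complex conjugation. The total mass of a measure $\nu$ is $|\nu|$. \emph{Vague} convergence means convergence against compactly supported continuous functions. For functions on $\C_+$, convergence in $L^1_{\mathrm{loc}}$ means convergence in $L^1$ on every bounded subset. The letters $i,j,l$, when used as subscripts together, denote distinct elements of $\{-,+,0\}$.

\section{Formulation of the Problem in Terms of Potentials}
\label{sec:formulation}
\subsection{Scattering from the left and from the right}
Let $M^-(x,t)$ and $M^+(x,t)$ be the mass of $u(\cdot,t)$ to the left and to the right of $x$, so that $M^-+M^+=M$.
\begin{proposition}
We have $0<|\m^\pm|\le1$ in $\overline{\C}_+$, with $|\m^\pm|=1$ on $\R$. Moreover,
\[
\lim_{Y\to+\infty}-2Y\log|\m^\pm(x,t;iY)|=M^\pm(x,t),\qquad\lim_{Y\to+\infty}-2Y\log|a(iY)|=M.
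\]
\label{prop:Jost}
\end{proposition}
\begin{proof}
By \eqref{eq:Lax}, $\partial_x|\m^-|^2=-4\Im\lambda\,|m^-_2|^2$ and $\partial_x|\m^+|^2=4\Im\lambda\,|m_1^+|^2$. This gives the bounds. At $\lambda=iY$,
\[
m^-_1(x)=1+\int_{-\infty}^xum_2^-\,dx',\qquad m_2^-(x)=-\int_{-\infty}^xe^{-2Y(x-x')}u^*m_1^-\,dx'.
\]
Thus $m_1^-\to1$ uniformly and $2Ym_2^-\to-u^*$ in $L^2(\R)$. Hence $Y(1-|\m^-|^2)\to M^-$ uniformly in $x$. The statement for $a$ follows because $|\m^-|\to|a|$ as $x\to+\infty$. The case of $\m^+$ is the same.
\end{proof}

For $\lambda\in\C_+$ and $p\in\overline\C_+$ define
\[
K(\lambda,p):=\frac1{4\Im p}\log\left|\frac{\lambda-p^*}{\lambda-p}\right|\quad(\Im p>0),\qquad
K(\lambda,p):=\frac{\Im\lambda}{2|\lambda-p|^2}\quad(p\in\R),
\]
and write $\K\sigma(\lambda):=\int K(\lambda,p)\,d\sigma(p)$. The kernel is continuous for $p\neq\lambda$, and
\begin{equation}
0\le K(\lambda,p)\le\frac1{2|\lambda-p|},\qquad\e K(\e\zeta,p)=K(\zeta,p/\e),\qquad\lim_{Y\to+\infty}2YK(iY,p)=1.
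\label{eq:K}
\end{equation}
\begin{lemma}
In the following, all measures are finite positive measures on $\overline\C_+$.
\begin{itemize}
\item[(i)] If $V\ge0$ is superharmonic in $\C_+$ and $2YV(iY)\to M_0<\infty$, then $V=\K\sigma$ with $|\sigma|\le M_0$. Equality holds if $\Im p$ is bounded on the support of $\sigma$.
\item[(ii)] The restriction of $\sigma$ to $\R$ is the vague limit of $\frac2\pi\K\sigma(p+i\delta)\,dp$ as $\delta\downarrow0$. If $U\subset\C$ is open and $\K\sigma'\ge\K\sigma-C\Im\lambda$ a.e.\ in $U\cap\C_+$, then $\sigma'\ge\sigma$ on $U\cap\R$, and $\sigma'(\{p\})\ge\sigma(\{p\})$ for $p\in U\cap\C_+$.
\item[(iii)] If $\sigma_n\to\sigma$ vaguely with $|\sigma_n|$ bounded, then $\K\sigma_n\to\K\sigma$ in $L^1_{\mathrm{loc}}$.
\end{itemize}
\label{lem:pot}
\end{lemma}
\begin{proof}
(i) The Riesz and Herglotz representation theorems give $V=\K\sigma+c\Im\lambda$, and $c=0$ because $V(iY)\to0$. Now use \eqref{eq:K} with Fatou's lemma or dominated convergence.

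(ii) The measure $\frac2\pi K(p+i\delta,p')\,dp$ has mass $\min(1,\delta/\Im p')$. It tends to $\delta_{p'}$ if $p'$ is real and to zero otherwise. This proves the first claim. An a.e.\ inequality between superharmonic functions holds everywhere, so the comparison on $\R$ follows. For $p\in\C_+$, the mean of $\K\sigma$ over $|\lambda-p|=r$, divided by $\log(1/r)$, tends to $\sigma(\{p\})/(4\Im p)$ as $r\to0$. This gives the comparison of atoms.

(iii) For the truncated kernel $\min(K,L)$ the potentials converge pointwise and boundedly. By \eqref{eq:K} the truncation error is $\bo(1/L)$ in $L^1$, uniformly in $n$.
\end{proof}
By \eqref{eq:factor}, Proposition~\ref{prop:Jost}, and Lemma~\ref{lem:pot}(i), there are measures $\nu^\pm=\nu^\pm(x,t)$ such that
\begin{equation}
-\log|a|=\K\nu,\quad|\nu|=M,\qquad-\log|\m^\pm|=\K\nu^\pm,\quad|\nu^\pm|\le M^\pm.
\label{eq:nupm}
\end{equation}
The pair $\nu^\pm$ is analogous to the partition $\Delta\cup\nabla$ of the eigenvalues in \cite{BM}.

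\subsection{Removal of singularities. Three-term inequalities}
Let $\T(x,t;\lambda)$ be the matrix solution of \eqref{eq:Lax} that equals the identity at $(x,t)=(0,0)$. It is entire in $\lambda$ and has determinant one. It also satisfies $\T(\lambda^*)^\dagger=\T(\lambda)^{-1}$. Hence it is unitary on $\R$, and $\|\T(\lambda^*)\|=\|\T(\lambda)^{-1}\|=\|\T(\lambda)\|\ge1$. Writing $\ps_0^\pm$ for the values at $(0,0)$, we have $\ps^\pm=\T\ps_0^\pm$. Set
\[
N_-:=|\ps^-|,\qquad N_+:=|\ps^+|,\qquad N_0:=|a|\,\|\T\|,\qquad\omega(\lambda):=\min(|\ps_0^-|,|\ps_0^+|).
\]
Since $\ps_0^\pm$ are smooth, nonvanishing, and of length one on $\R$,
\begin{equation}
e^{-C\Im\lambda}\le\omega(\lambda)\le1\quad\text{on bounded subsets of $\overline\C_+$}.
\label{eq:omega}
\end{equation}
\begin{proposition}
For all $(x,t)$ and all $\lambda\in\C_+$,
\begin{equation}
\omega N_i\le N_j+N_l,\qquad N_iN_j\ge\omega|a|,\qquad N_0\le2e^{|\Im\theta|}.
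\label{eq:three}
\end{equation}
\end{proposition}
\begin{proof}
We have $a\T=[\ps^-,\ps^+]\operatorname{adj}[\ps_0^-,\ps_0^+]$, and the rows of the adjugate have length at most one. So $N_0\le N_-+N_+\le2e^{|\Im\theta|}$.

Next write $\ps_0^-=c\ps_0^++\mathbf{z}$ with $\mathbf z\perp\ps_0^+$. Then $|c|\le1/\omega$ and $|\mathbf z|=|a|/|\ps_0^+|\le|a|/\omega$. Applying $\T$ gives $\omega N_-\le N_++N_0$, and the roles of $\pm$ can be exchanged.

Finally, $N_-N_+\ge|\det[\ps^-,\ps^+]|=|a|$ and $N_\pm\|\T\|\ge|\T^{-1}\ps^\pm|\ge\omega$.
\end{proof}

\section{Sorting of the Spectrum}
\label{sec:sorting}
In this section $t_n\to\infty$ and $x_n/t_n\to-2\xi$. Passing to a subsequence, we assume that $\nu^\pm(x_n,t_n)\to\nu^\pm_\infty$ vaguely. By \eqref{eq:nupm},
\begin{equation}
\liminf_{n\to\infty}M^\pm(x_n,t_n)\ge|\nu^\pm_\infty|.
\label{eq:lsc}
\end{equation}

\subsection{Spectrum away from the stationary point. Proof of Theorem~\ref{thm:velocity}}
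\begin{proposition}
We have $\nu^-_\infty\ge\nu$ on $\{\Re p>\xi\}$ and $\nu_\infty^+\ge\nu$ on $\{\Re p<\xi\}$.
\label{prop:sort}
\end{proposition}
\begin{proof}
Let $\xi_n:=-x_n/(2t_n)$, so that $\Im\theta=2t_n(\Re\lambda-\xi_n)\Im\lambda$. Define $f_n:=\log^+\|e^{i\theta}\T\|$ for $\Im\lambda\ge0$ and $f_n:=0$ for $\Im\lambda<0$. As $\T$ is unitary on $\R$, the function $f_n$ is continuous and subharmonic in $\C$.

By \eqref{eq:three}, $f_n\le\log2+\K\nu$ in the quadrant $\Re\lambda>\xi_n$, $\Im\lambda>0$. This majorant is integrable on bounded sets, by \eqref{eq:K}. The sub-mean inequality on discs therefore bounds $f_n$ on compact subsets of $\{\Re\lambda>\xi\}$, uniformly for large $n$. Since $f_n$ vanishes on $\R$, comparison with harmonic measure in half-discs improves this to $f_n\le C\Im\lambda$ in the upper half of each such set.

Multiplying $\omega N_-\le N_++N_0$ by $e^{-\Im\theta}$ now gives, on these sets,
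\[
\omega|\m^-|\le e^{-2\Im\theta}+|a|e^{C\Im\lambda}.
\]
The first term on the right tends to zero pointwise. By \eqref{eq:omega} and Lemma~\ref{lem:pot}(iii), $\K\nu_\infty^-\ge\K\nu-C'\Im\lambda$ a.e.\ there. As $\nu$ is purely atomic in $\C_+$, Lemma~\ref{lem:pot}(ii) gives the first claim. The second follows in the same way from $e^{-i\theta}\T$.
\end{proof}
If $\nu(\Re p=\xi)=0$, the two lower bounds given by \eqref{eq:lsc} and Proposition~\ref{prop:sort} add up to $|\nu|=M=M^-+M^+$. Both are then equalities. Since the sequence was arbitrary, $M^-(-2\xi t,t)\to\nu(\Re p>\xi)$ for all but countably many $\xi$. The total masses agree, so this proves Theorem~\ref{thm:velocity}.

\subsection{Interpolation of norming constants. Solitons on the ray}
\begin{proposition}
Let $\lambda_j$ be an eigenvalue with $\Re\lambda_j=\xi$. If $\pm(x_n+2\xi t_n)/\log t_n\to+\infty$, then $\nu_\infty^\mp(\{\lambda_j\})\ge\nu(\{\lambda_j\})$.
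\label{prop:ray}
\end{proposition}
\begin{proof}
We take the upper sign; the other case is symmetric. Let $d$ be the multiplicity of $\lambda_j$. Choose a component of $\ps_0^+$ that is nonzero at $\lambda_j$, and let $\beta$ be the corresponding component of $\ps_0^-$ divided by it. Then $\beta$ is analytic near $\lambda_j$, and $\ps_0^--\beta\ps_0^+$ is $a$ times an analytic vector. Applying $\T$, we see that $\m^--\beta e^{2i\theta}\m^+$ vanishes to order $d$ at $\lambda_j$.

By Cauchy's estimates for $\m^+$, the derivatives of $\m^-$ of order less than $d$ at $\lambda_j$ are therefore $\bo(t_n^de^{-2\Im\lambda_j(x_n+2\xi t_n)})$. They tend to zero, so every locally uniform limit $\m^-_\infty$ of $\m^-$ vanishes to order $d$ at $\lambda_j$. Since $-\log|\m_\infty^-|=\K\nu_\infty^-$, Lemma~\ref{lem:pot}(ii) applies.
\end{proof}

\section{Construction of the $g$-Function}
\label{sec:g}
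The Galilean transformation in \eqref{eq:q} replaces $a(\lambda)$ by $a(\lambda+\xi)$. In proving Theorem~\ref{thm:profile} we may therefore take $\xi=0$. In this section $\mu>0$, $s>0$, and $|y|<3s\ell$, that is, $|\alpha|<\ell$. Put $x=y/\e^2$, $t=s/\e^3$, and $\lambda=\e\zeta$, so that
\[
\e\theta=\Theta(\zeta):=y\zeta+s\zeta^2.
\]
The image of $\nu$ under $p\mapsto p/\e$ tends vaguely to $\mu\delta_0$. By \eqref{eq:K} and Lemma~\ref{lem:pot}(iii),
\begin{equation}
-\e\log|a(\e\zeta)|\to P(\zeta):=\frac{\mu\Im\zeta}{2|\zeta|^2}\quad\text{in $L^1_{\mathrm{loc}}$}.
\label{eq:P}
\end{equation}
This is the source of universality: on this scale, only the atom is visible in $a$.

\subsection{The genus-zero phase}
We need a phase $h=\Theta+g$, with $g$ bounded at infinity, whose continuation has the pole $\pm\mu/(4\zeta)$ at the origin. Take
\[
h(\zeta):=\frac{sR(\zeta)^3}{\zeta},\qquad R(\zeta)^2:=\zeta^2-2\alpha\zeta+\ell^2=(\zeta-\alpha)^2+\rho.
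\]
The branch points are $\zeta_0:=\alpha+i\sqrt\rho$ and $\zeta_0^*$, both on the circle $|\zeta|=\ell$. We use $h$ and $R$ only for $|\zeta|>\ell$, with $R\sim\zeta$ at infinity. Let
\[
\mu^-:=\int_{-\infty}^y\rho\,dy'=\frac\mu2+s(\alpha^3-3\alpha\ell^2),\qquad\mu^+:=\mu-\mu^-.
\]
The Laurent series of $h$ has real coefficients, and direct calculation gives
\begin{equation}
h=\Theta+\frac{3s}2(\ell^2+\alpha^2)+\frac{\mu^--\mu^+}{4\zeta}+\bo(\zeta^{-2}),\qquad h_y=R,\qquad h_s=(\zeta+\alpha)R.
\label{eq:h}
\end{equation}

\subsection{Three branches of the phase}
We can avoid tracing the level curves of $\Im h$ by working with
\[
w(\zeta):=s^{2/3}\zeta^{-2/3}(\zeta^2-2\alpha\zeta+\ell^2),
\]
defined with the principal power. This function is analytic in $\C_+$ and vanishes there only at $\zeta_0$, and $w^3=h^2$. Divide the $w$-plane into the sectors
\[
S_+:=\{0<\arg w<\tfrac{2\pi}3\},\quad S_-:=\{\tfrac{2\pi}3<\arg w<\tfrac{4\pi}3\},\quad S_0:=\{-\tfrac{2\pi}3<\arg w<0\}.
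\]
Let $A_i(w):=-|\Im w^{3/2}|$ in $S_i$ and $A_i(w):=|\Im w^{3/2}|$ elsewhere. Each $A_i$ is continuous and vanishes on the three boundary rays. It is harmonic except on the closed ray that does not bound $S_i$. Put $H_i:=A_i\circ w$.
\begin{proposition}
The functions $H_i$ are continuous on $\overline\C_+\setminus\{0\}$ and have the following properties.
\begin{itemize}
\item[(i)] At each $\zeta\in\C_+\setminus\{\zeta_0\}$, either all three are harmonic near $\zeta$, or two are harmonic near $\zeta$ and all three vanish at $\zeta$.
\item[(ii)] They vanish on $\R\setminus\{0\}$.
\item[(iii)] For large $|\zeta|$, $H_\mp=\pm\Im h$ and $H_0=|\Im h|$.
\item[(iv)] As $\zeta\to0$, $H_\pm=\frac12P+\bo(1)$ and $H_0=-\frac12P+\bo(1)$.
\end{itemize}
\label{prop:H}
\end{proposition}
\begin{proof}
Property (i) is inherited from the $A_i$. For (ii), note that $R^2>0$ on $\R$, so $\arg w=0$ for $\zeta>0$ and $\arg w=-2\pi/3$ for $\zeta<0$.

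For large $\zeta$ the factor $R^2/\zeta^2$ is close to $1$ and is real on $\R$, so its argument is $o(\sin\arg\zeta)$. Hence $\arg w=\frac43\arg\zeta+o(\sin\arg\zeta)$ lies in $(0,4\pi/3)$. With this choice of argument $w^{3/2}=h$, which gives (iii).

For small $\zeta$ we get $\arg w=-\frac23\arg\zeta+o(\sin\arg\zeta)$ in the same way. So $w\in S_0$ and $w^{3/2}=s\ell^3/\zeta+\bo(1)$. Since $s\ell^3=\mu/4$, this gives (iv).
\end{proof}

\section{Use of the $g$-Function}
\label{sec:use}
\subsection{A maximum principle}
\begin{proposition}
In the setting of \S\ref{sec:g}, $\e\log N_i(\e\zeta)\to H_i(\zeta)-\frac12P(\zeta)$ in $L^1_{\mathrm{loc}}$ for each $i\in\{-,+,0\}$.
\label{prop:main}
\end{proposition}
\begin{proof}
It suffices to show that every sequence $\e\to0$ has a subsequence with this limit.

\emph{Compactness.} We may assume that the images of $\nu^\pm$ under $p\mapsto p/\e$ converge vaguely to measures $\hat\nu^\pm$. Then $-\e\log|\m^\pm(\e\zeta)|\to\K\hat\nu^\pm$ in $L^1_{\mathrm{loc}}$.

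The functions $\e\log\|\T(\e\zeta)\|$ are nonnegative, subharmonic in all of $\C$, and symmetric about $\R$. By \eqref{eq:three} and \eqref{eq:P} they are bounded in $L^1$ on discs, and hence locally uniformly bounded. A subsequence therefore converges in $L^1$ on discs to a subharmonic function $W$. This function is bounded near $\zeta=0$ and satisfies $W\le|\Im\Theta|+P$ in $\C_+$.

Thus $\e\log N_i(\e\zeta)+\frac12P$ converges in $L^1_{\mathrm{loc}}$, and we may assume a.e., to the subharmonic function $\Phi_i$ on $\C_+$ given by
\begin{equation}
\Phi_\mp:=\pm\Im\Theta-\K\hat\nu^\mp+\tfrac12P,\qquad\Phi_0:=W-\tfrac12P.
\label{eq:Phi}
\end{equation}
By \eqref{eq:omega}, \eqref{eq:three}, and \eqref{eq:P},
\begin{equation}
\Phi_i\le\max(\Phi_j,\Phi_l),\qquad\Phi_i+\Phi_j\ge0.
\label{eq:ultra}
\end{equation}
These inequalities hold a.e., and so everywhere, because both sides are subharmonic.

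\emph{Subharmonicity of the error.} Consider the upper semicontinuous function
\[
D:=\max_i\,(\Phi_i-H_i).
\]
Let $\zeta\in\C_+\setminus\{\zeta_0\}$. We claim that the maximum at $\zeta$ is attained by an index $j$ for which $H_j$ is harmonic near $\zeta$. By Proposition~\ref{prop:H}(i), we need only consider the case that all $H_i(\zeta)$ vanish and just one index is bad. In that case the first inequality in \eqref{eq:ultra} shows that the maximum is attained at least twice, which proves the claim.

Since $\Phi_j-H_j$ is subharmonic near $\zeta$, lies below $D$, and equals $D$ at $\zeta$, the function $D$ satisfies the sub-mean inequality on small circles about $\zeta$. So $D$ is subharmonic in $\C_+\setminus\{\zeta_0\}$.

\emph{Boundary behavior.} From \eqref{eq:Phi},
\[
\Phi_\mp\le\pm\Im\Theta+\tfrac12P,\qquad\Phi_0\le|\Im\Theta|+\tfrac12P,\qquad\Phi_0\le-\tfrac12P+\bo(1)\ \text{near $0$}.
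\]
By Proposition~\ref{prop:H} and \eqref{eq:h}, $D$ is therefore bounded above, and $\limsup D\le0$ at infinity and at each point of $\R\setminus\{0\}$. For a subharmonic function that is bounded above, the maximum principle allows finitely many exceptional boundary points \cite{Ransford}, here $0$ and $\zeta_0$. Hence $D\le0$, that is, $\Phi_i\le H_i$.

Almost every $\zeta$ has $w(\zeta)\in S_i$ for some $i$. Then $H_i+H_j=0$ for both $j\ne i$, and the second inequality in \eqref{eq:ultra} forces equality for all three indices.
\end{proof}

\subsection{Recovery of the mass density. Proof of Theorem~\ref{thm:profile}(a)}
Fix $s>0$ and $y\ne0$. We claim that
\begin{equation}
\int_{-\infty}^y|q_\e|^2\,dy'=M^-\left(\frac y{\e^2},\frac s{\e^3}\right)\to\nu(\Re p>0)+\mu_{\mathrm{sol}}\mathbf 1_{y>0}+\int_{-\infty}^y\rho\,dy'.
\label{eq:cdf}
\end{equation}
This implies (a).

First let $\mu>0$ and $|y|<3s\ell$. Take a subsequence along which both $\hat\nu^\pm$ and the measures $\nu_\infty^\pm$ of \S\ref{sec:sorting} exist. For large $|\zeta|$, Propositions~\ref{prop:H} and \ref{prop:main} with \eqref{eq:h} give
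\[
\K\hat\nu^\mp=\tfrac12P\mp\Im(h-\Theta)=\frac{\mu^\mp\Im\zeta}{2|\zeta|^2}+\bo(|\zeta|^{-2}).
\]
Near infinity this function is harmonic and vanishes on $\R$. So $\hat\nu^\mp$ has compact support, and $|\hat\nu^\mp|=\mu^\mp$ by Lemma~\ref{lem:pot}. Undoing the dilation, we obtain $\nu_\infty^\mp(\{0\})\ge\mu^\mp$. Propositions~\ref{prop:sort} and \ref{prop:ray} concern the rest of $\overline\C_+$. Together they yield
\[
|\nu_\infty^-|\ge\nu(\Re p>0)+\mu_{\mathrm{sol}}\mathbf 1_{y>0}+\mu^-,\qquad
|\nu_\infty^+|\ge\nu(\Re p<0)+\mu_{\mathrm{sol}}\mathbf 1_{y<0}+\mu^+.
\]
The right-hand sides add up to $M$, so \eqref{eq:lsc} gives \eqref{eq:cdf}.

If $\mu=0$, the same count works with $\mu^\pm=0$. If $\mu>0$ and $y\ge3s\ell$, monotonicity in $y$ and the case already proved give the lower bound in \eqref{eq:cdf}. The upper bound follows from $\liminf M^+\ge\nu(\Re p<0)$. The case $y\le-3s\ell$ is symmetric.\qed

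\subsection{Strong convergence. Proof of Theorem~\ref{thm:profile}(b)}
Let $\Omega:=\{s>0,\ 0<|y|<3s\ell\}$. By (a) and dominated convergence, $|q_\e|^2\,dy\,ds\to\rho\,dy\,ds$ vaguely on $\{y\ne0,\ s>0\}$. This limit gives no mass to the complement of $\Omega$. So it suffices to treat $\mu>0$ and to work on compact subsets of a relatively compact open set $\Omega'\subset\Omega$. It also suffices to argue along a subsequence of any given sequence.

For $\ps=\ps^+$ define
\[
n:=\frac{2\psi_1\psi_2^*}{|\ps|^2},\qquad z:=\frac{|\psi_1|^2-|\psi_2|^2}{|\ps|^2},\qquad L_\e:=\e\log|\ps|,
\]
so that $|n|^2+z^2=1$. At $\lambda=\e\zeta$ with $\zeta=\kappa+i\delta$, the Lax pair \eqref{eq:Lax} gives the exact identities
\begin{equation}
\partial_yL_\e=\delta z,\qquad\partial_sL_\e=\delta\left(2\kappa z-\Im(q_\e n^*)\right),\qquad\e\partial_yn=-2i\kappa n-2q_\e z-2\delta zn.
\label{eq:Bloch}
\end{equation}
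Since $|a|\le|\m^+|\le1$, the convergence in Proposition~\ref{prop:main} can be integrated over $(y,s)\in\Omega'$. Along a subsequence, for a.e.\ large $\zeta$, we thus have $L_\e\to-\Im h-\frac12P$ in $L^1(\Omega')$. Choose such a $\zeta$ with $\delta$ small and $\kappa\in[\kappa_0,\kappa_0+1]$, where $\kappa_0$ is large and depends only on $\Omega'$.

Write $R=R(\kappa)>0$ and $z_0:=-(\kappa-\alpha)/R$, so that $R^2(1-z_0^2)=\rho$. By \eqref{eq:h} and \eqref{eq:Bloch}, in the sense of distributions on $\Omega'$,
\[
z\to-\frac{\Im R(\zeta)}\delta=z_0+\bo(\delta),\qquad
\Im(q_\e n^*)\to\frac{\Im[(\zeta+\alpha-2\kappa)R(\zeta)]}\delta=\frac\rho R+\bo(\delta).
\]
Now consider the nonnegative quantity
\[
\mathcal E:=|q_\e-iRn|^2+R^2(z-z_0)^2=|q_\e|^2-2R\Im(q_\e n^*)+R^2(1-2z_0z+z_0^2).
\]
The last expression is affine in quantities whose weak limits we know. Its limit is $\rho-2\rho+\rho+\bo(\delta)$. Hence $\limsup\int\mathcal E\,dy\,ds=\bo(\delta)$ on compact subsets of $\Omega'$.

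We have $(R|n|-\sqrt\rho)^2\le|R^2|n|^2-\rho|\le2R^2|z-z_0|$. It follows that $\limsup\||q_\e|-\sqrt\rho\|_{L^2}^2=\bo(\delta^{1/2})$ on these sets. The left-hand side is independent of $\delta$, so it is zero.

The third identity in \eqref{eq:Bloch} can be written as
\[
\e\partial_yn-ikn=-2iRn(z-z_0)-2(q_\e-iRn)z-2\delta zn.
\]
The right-hand side is bounded by $4\mathcal E^{1/2}+2\delta$. Integrating over an interval of length $\e|X|$ gives $n(y+\e X,s)-e^{ikX}n(y,s)=\bo(\delta^{1/2})+o(1)$ locally in $L^2$. We may replace $iRn$ by $q_\e$ with an error of the same size. Letting $\delta\to0$ completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor}}
The second inequality in \eqref{eq:failure} follows from Theorem~\ref{thm:profile}(a) with $s=1$ and $\e=t^{-1/3}$, because $\sup_y|q_\e|=t^{1/3}\|u\|_{L^\infty}$ and $\max\sqrt\rho=(\mu/4)^{1/3}$.

For the first, fix $\delta>0$. Since $\nuc$ is singular, it is carried by an open set $V$ of such small Lebesgue measure that $\|u_{\mathrm{rad}}\|_{L^2(-2tV)}<\delta$ for all $t$. Let $Z_t$ be the set $-2tV$ with the $J$ intervals belonging to $u_{\mathrm{sol}}$ removed. For large $t$,
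\[
\|u-u_{\mathrm{sol}}-u_{\mathrm{rad}}\|_{L^2(\R)}\ge\|u\|_{L^2(Z_t)}-2\delta.
\]
Let $x_j(t)$ be the centers of the intervals. Any sequence of times has a subsequence along which $-x_j/(2t)\to\xi_j\in[-\infty,\infty]$. When $\xi_j$ is finite we may also assume that $(x_j+2\xi_jt)/t^{2/3}$ converges in $[-\infty,\infty]$.

Fix $r>0$. By Theorem~\ref{thm:velocity}, the part of $Z_t$ on which $-x/(2t)$ is farther than $r$ from every $\xi_j$ has limiting mass at least $\nuc(V\setminus\bigcup_j[\xi_j-r,\xi_j+r])$. By Theorem~\ref{thm:profile}(a), each distinct $\xi_j\in V$ contributes a further $\nuc(\{\xi_j\})$, because on the scale $t^{2/3}$ the removed intervals shrink to finitely many points. Letting $r\to0$ gives $\liminf\|u\|_{L^2(Z_t)}^2\ge\nuc(\R)$. Now let $\delta\to0$.

The last statement of the corollary follows from Theorem~\ref{thm:data}.\qed

\section{Construction of Initial Data Containing a Condensate}
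\label{sec:data}
We glue together two half-line potentials, neither of which has any spectral singularity. The use of half-line data to produce singular examples is in the spirit of \cite{Zhou89}.

\subsection{The inverse problem without solitons}
\begin{rhp}
Given $r\in\mathcal S(\R)$ and $x\in\R$, find a $2\times2$ matrix $\mathbf M(\lambda)$ as follows.
\begin{itemize}
\item[]\textbf{Analyticity:} $\mathbf M$ is analytic in $\C\setminus\R$ with continuous boundary values.
\item[]\textbf{Jump Condition:} On $\R$, $\mathbf M_+=\mathbf M_-\begin{bmatrix}1&r^*e^{-2i\lambda x}\\0&1\end{bmatrix}\begin{bmatrix}1&0\\re^{2i\lambda x}&1\end{bmatrix}$.
\item[]\textbf{Normalization:} $\mathbf M$ tends to the identity as $\lambda\to\infty$.
\end{itemize}
\label{rhp}
\end{rhp}
We use the following classical facts \cite{FT,Zhou98}. This problem has a unique solution, and $v(x):=2i\lim_{\lambda\to\infty}\lambda M_{12}$ belongs to $\mathcal S(\R)$. The coefficient $a_v$ of the potential $v$ has no zeros in $\overline\C_+$. For real $\lambda$ we have $|a_v|^2(1+|r|^2)=1$ and $\m^-=a_v[1,re^{2i\lambda x}]^{\mathsf T}+o(1)$ as $x\to+\infty$. The left Marchenko equation for $v$ has, up to sign, the kernel
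\[
F(X):=\frac1{2\pi}\int_\R\frac{r^*a_v^*}{a_v}e^{-i\lambda X}\,d\lambda.
\]
Solving that equation by iteration gives
\begin{equation}
|v(x)|\le4\sup_{X\le2x}|F(X)|\qquad\text{whenever}\quad\int_{-\infty}^{2x}|F|\,dX\le\tfrac12.
\label{eq:Marchenko}
\end{equation}

\subsection{Gluing. Correction at infinity}
\begin{proposition}
Let $G$ be analytic in $\C_+$ and continuous on $\overline\C_+\cup\{\infty\}$. Suppose that $G\ne-1$ there and that $G-1\in\mathcal S(\R)$. Let $v$ correspond to $r:=(1-G)/(1+G)$. Then $v$ vanishes for $x\ge0$, and the Schwartz function $u_0(x):=v(x)+v(-x)^*$ has
\begin{equation}
a=\frac{4a_v^2}{(1+G)^2}\,G\quad\text{in $\overline\C_+$},\qquad|a|=\frac1{\cosh(\log|G|)}\quad\text{on $\R$}.
\label{eq:aG}
\end{equation}
In particular, $a$ has the same zeros and the same singular inner factor as $G$.
\label{prop:glue}
\end{proposition}
\begin{proof}
For $x\ge0$ the function $re^{2i\lambda x}$ is analytic in $\C_+$ and tends to zero at infinity. Riemann-Hilbert Problem~\ref{rhp} is then solved by the lower triangular factor in $\C_+$ and the inverse of the upper triangular factor in $\C_-$. So $v(x)=0$.

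The vector $\ps_0^-$ depends only on the potential for $x<0$, and therefore $\ps_0^-=a_v[1,r]^{\mathsf T}$. Since $u_0(-x)^*=u_0(x)$, the first equation in \eqref{eq:Lax} is invariant under $x\mapsto-x$ combined with an exchange of components. Hence $\ps_0^+=a_v[r,1]^{\mathsf T}$ and $a=a_v^2(1-r^2)$, which is \eqref{eq:aG}. The factor multiplying $G$ is bounded above and away from zero, so it is outer.
\end{proof}
Note that $\ps_0^--\ps_0^+$ is divisible by $G$. However many zeros $G$ has, all the norming constants are thus interpolated by the single function $\beta\equiv1$. As in \cite{BM}, individual poles never appear, and this is why we may insert the limit \eqref{eq:ensemble} into $G$.

\begin{lemma}
Let $G_0$ be analytic in $\C_+$ and smooth on $\overline\C_+\cup\{\infty\}$, with $G_0(\infty)=1$ and $G_0\ne-1$. There is $\phi\in C_c^\infty([0,\infty))$ such that $\hat\phi(\lambda):=\int_0^\infty\phi(X)e^{i\lambda X}dX$ is arbitrarily small in $L^\infty(\C_+)$ and $L^2(\R)$, and $G:=G_0e^{\hat\phi}$ satisfies the hypotheses of Proposition~\ref{prop:glue}.
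\label{lem:Borel}
\end{lemma}
\begin{proof}
Integration by parts gives the expansion $\hat\phi\sim\sum_{d\ge1}\phi^{(d-1)}(0)(i/\lambda)^d$ as $\lambda\to\infty$ with $\Im\lambda\ge-1$, and it can be differentiated. By Borel's lemma we can choose $\phi$ so that this series cancels that of $\log G_0$. Then $G-1\in\mathcal S(\R)$.

Multiplying $\phi$ by a cutoff equal to $1$ near $0$ preserves this property and makes $\phi$ as small as we like in $L^1$ and $L^2$. Since $\inf|1+G_0|>0$, we then have $G\ne-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:data}(a)}
Choose $\vartheta$ with $2\gamma<\vartheta<1$. For $\tau>0$ put
\[
G_0(\lambda):=e^{-i\mu/(2\lambda)}B(\lambda),\qquad B(\lambda):=\exp\left(1-(1+i\tau/\lambda)^\vartheta\right).
\]
The function $B$ is analytic off the segment $[-i\tau,0]$, including at infinity. If $\Re Z\ge1$ and $Z\ne1$, then $\Re Z^\vartheta>1$. Hence $|G_0|<1$ in $\overline\C_+$, while $G_0(\infty)=1$. Since $\vartheta<1$,
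\begin{equation}
|B(\lambda)|\le Ce^{-c_1|\lambda|^{-\vartheta}}
\label{eq:flat}
\end{equation}
near $0$ in a sector slightly larger than $\overline\C_+$. So $G_0$ is smooth up to $\lambda=0$. Also $B$ is outer, because its only boundary zero is $0$ and $Y\log B(iY)\to0$ as $Y\downarrow0$.

Lemma~\ref{lem:Borel} and Proposition~\ref{prop:glue} now give a Schwartz datum with no eigenvalues and $\nuc=\mu\delta_0$.

\emph{Mass.} By Lemma~\ref{lem:pot}(i), $-\frac2\pi\int_\R\log|B|\,dp=2\vartheta\tau$. Using \eqref{eq:aG} and $\log\cosh(A+A')\le|A|+\frac12A'^2$, we find
\[
M-\mu=\frac2\pi\int_\R\log\cosh\left(\log|B|+\Re\hat\phi\right)dp\le2\vartheta\tau+\frac1\pi\|\hat\phi\|_{L^2}^2.
\]
This is less than $\delta$ if first $\tau$ and then $\hat\phi$ are chosen small.

\emph{Decay.} Let $G^\sharp(\lambda):=G(\lambda^*)^*$. On $\R$,
\[
\frac{r^*a_v^*}{a_v}=\frac{1+f}{2a_v^2},\qquad\text{where}\quad1+f:=\frac{(1+G)(1-G^\sharp)}{1+GG^\sharp}.
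\]
Consider the region $\Lambda:=\{0\le\Im\lambda\le c\min(1,|\Re\lambda|^{2-\vartheta})\}$. In $\Lambda$ we have $|e^{i\mu/(2\lambda)}|\le\exp(\frac12c\mu|\lambda|^{-\vartheta})$. For all small $c$, \eqref{eq:flat} therefore gives $|G|+|G^\sharp|\le Ce^{-c_1|\lambda|^{-\vartheta}/2}$ near $0$ in $\Lambda$.

Away from $0$, the function $1+GG^\sharp$ is uniformly continuous near $\R$ and is at least $1$ on $\R$. So for small $c$, the function $f$ is analytic in $\Lambda\setminus\{0\}$ and is $\bo(e^{-c_1|\lambda|^{-\vartheta}/2})$ at $0$, while $1+f$ decays rapidly at infinity.

For $X<0$, move the contour defining $F(X)$ to the upper boundary of $\Lambda$. The part with $|\Re\lambda|\ge1$ contributes $\bo(e^{-c|X|})$. On the remaining part, the term $1/(2a_v^2)$ is analytic in $\C_+$, so its contour can be moved up to $\Im\lambda=c$ with the same bound. The term $f/(2a_v^2)$ contributes at most a constant times
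\[
\sup_{0<p\le1}\exp\left(-c|X|p^{2-\vartheta}-c_2p^{-\vartheta}\right)\le\exp\left(-c_3|X|^{\vartheta/2}\right),
\]
as one sees by comparing $p$ with $|X|^{-1/2}$. Since $\vartheta/2>\gamma$, \eqref{eq:Marchenko} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:data}(b)}
Let $\sigma\neq0$ be the given measure and $E$ its support. By \eqref{eq:Carleson}, $E$ has Lebesgue measure zero. Put $S(\lambda):=\exp(\frac i2\int(p-\lambda)^{-1}d\sigma(p))$.

We use a theorem of Taylor and Williams \cite{TW}, transferred to the half-plane. It states that under \eqref{eq:Carleson} there is an outer function $B$, smooth on $\overline\C_+\cup\{\infty\}$, that vanishes exactly on $E$ and vanishes there to infinite order. Normalize it by $B(\infty)=1$. Each derivative of $S$ is bounded by a negative power of $\operatorname{dist}(\lambda,E)$ near $E$, so $SB$ is smooth. Set
\[
G_0(\lambda):=S(\lambda)B(\lambda)\frac{\lambda+i\tau L}{\lambda+iL},\qquad0<2\tau\sup|B|<1.
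\]
For $|\lambda|\le\tau L$ we have $|G_0|<1$. For $|\lambda|\ge\tau L$ with $L$ large, both $SB$ and the rational factor have argument in $(-\frac\pi2,\frac\pi2)$. So $G_0\ne-1$. The inner factor of $G_0$ is $S$, and Lemma~\ref{lem:Borel} and Proposition~\ref{prop:glue} give the required datum.\qed

\appendix
\section{Proof of Proposition~\ref{prop:restrict}}
\label{app}
Suppose that $a$ vanishes to finite order $d\ge0$ at $\xi\in\R$. Then $a(\lambda)/(\lambda-\xi)^d$ is continuous and nonzero near $\xi$ in $\overline\C_+$. By Lemma~\ref{lem:pot}(ii), the restriction of $\nu$ to $\R$ is absolutely continuous near $\xi$. Hence $a$ vanishes to infinite order at every point of $E$. The set $E$ is compact because $a\to1$ at infinity. Since $|a(p)|\le C\operatorname{dist}(p,E)$ and $\log|a|$ is integrable, \eqref{eq:Carleson} follows.

Now assume that $|u_0(x)|\le Ce^{-c|x|^{1/2}}$. Iterating the integral equations for $\m^-$ gives
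\[
a(\lambda)=1+\sum_{J\ge1}(-1)^J\int_{x_1<\dots<x_{2J}}e^{2i\lambda X}\prod_{j=1}^Ju_0(x_{2j-1})^*u_0(x_{2j})\,dx,\qquad X:=\sum_{j=1}^J(x_{2j}-x_{2j-1}).
\]
Here $\sqrt X\le\sum_j|x_j|^{1/2}$ and $X^d\le(2d)!\,(2/c)^{2d}e^{c\sqrt X/2}$. Therefore $|a^{(d)}|\le C^{d+1}(2d)!$ on $\R$.

If $\xi\in E$, Taylor's formula gives $|a(p)|\le C(C'd\,|p-\xi|)^d$ for every $d\ge1$. Optimizing in $d$ yields $|a(p)|\le Ce^{-c'/|p-\xi|}$ near $\xi$. This contradicts the integrability of $\log|a|$, so $E$ is empty.\qed

\end{document}
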